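\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\mader}{\operatorname{mader}_{\chi}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}

\title{Chromatic number and forced subdivisions at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $F$, let $\mader(F)$ be the least $k$ for which chromatic number at least $k$ forces a subdivision of $F$. We prove that $\mader(F)=O(m/\log(m/h))$ whenever $F$ has $h$ vertices and $m\ge 2h$ edges, and that this is best possible for all $h$ and $m$. This solves the quantitative form of Haj\'os' problem at every edge density, up to an absolute constant factor.

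The case of complete graphs is a conjecture of Fox, Lee and Sudakov, which was confirmed very recently. For $m\le h^2/\log h$, the best previous general bound was $O(m)$.
\end{abstract}

\section{Introduction}
How many colors are needed for a graph that contains no subdivision of a given graph $F$? For $F=K_t$, Haj\'os conjectured that $t-1$ colors are enough. Dirac~\cite{Dirac} proved this for $t=4$, but Catlin~\cite{Catlin} refuted it for $t\ge7$. Erd\H{o}s and Fajtlowicz~\cite{EF} then used random graphs to show that $\Omega(t^2/\log t)$ colors may be necessary.

Adapting the notation of Aboulker et al.~\cite{Aboulker}, we write $\mader(F)$ for the least $k$ such that all graphs $G$ with $\chi(G)\ge k$ contain a subdivision of $F$. The classical upper bound on this number comes from density.

\begin{theorem}[Bollob\'as and Thomason~\cite{BT96}]\label{thm:density}
There is an absolute constant $c$ such that average degree at least $c(h+m)$ forces a subdivision of every graph with $h$ vertices and $m$ edges.
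\end{theorem}

For complete graphs see also~\cite{BT98,KS}. Greedy coloring turns Theorem~\ref{thm:density} into the bound $\mader(F)=O(h+m)$. Average degree alone cannot give more: Im, Kim, Kim and Liu~\cite{IKKL} observed that Theorem~\ref{thm:density} has the right order for every dense $F$. Fox, Lee and Sudakov~\cite{FLS} conjectured that, for complete graphs, the chromatic number does better by a logarithmic factor. This was established in a recent preprint.

\begin{theorem}[\cite{Clique}]\label{thm:clique}
$\mader(K_t)=O(t^2/\log t)$.
\end{theorem}

Let $f(h,m)$ be the maximum of $\mader(F)$ over all graphs $F$ with $h$ vertices and $m$ edges. The two theorems give $f(h,m)=O(\min\{h+m,\,h^2/\log h\})$, and complete graphs show that $f(h,m)\ge h$. This leaves open the whole range between bounded average degree and positive edge density.

\begin{problem}\label{prob}
Determine the order of magnitude of $f(h,m)$.
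\end{problem}

The conjecture of Fox, Lee and Sudakov concerns the case $m=\binom h2$. We have not seen the problem stated in full generality, and we know of no earlier improvement on $O(h+m)$ for $m\le h^2/\log h$.

\subsection{Our results.}
We solve Problem~\ref{prob}. All implicit constants below are absolute unless a subscript says otherwise.

\begin{theorem}\label{thm:main}
Every graph $F$ with $h$ vertices and $m\ge2h$ edges satisfies
\[\mader(F)=O\left(\frac{m}{\log(m/h)}\right).\]
\end{theorem}

Random constructions supply the lower bounds.

\begin{proposition}\label{prop:lower}
Let $2h\le m\le\binom h2$.
\begin{itemize}
\item[(i)] Every graph $F$ with $h$ vertices and $m$ edges satisfies $\mader(F)=\Omega(m/\log h)$.
\item[(ii)] Some such graph satisfies $\mader(F)=\Omega(m/\log(m/h))$. As $m/h\to\infty$, almost all of them do.
\end{itemize}
\end{proposition}

\begin{corollary}
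For $2h\le m\le\binom h2$ we have $f(h,m)=\Theta(m/\log(m/h))$.
\end{corollary}

At polynomial densities we obtain the answer for each individual graph, and it does not depend on the structure of that graph.

\begin{corollary}\label{cor:each}
Let $\varepsilon>0$. Every graph $F$ with $h\ge2$ vertices and $m\ge h^{1+\varepsilon}$ edges satisfies $\mader(F)=\Theta_\varepsilon(m/\log m)$.
\end{corollary}

Our starting point is the method by which Gishboliner, Steiner and Szab\'o~\cite{GSS} force subdivisions of oriented cycles in digraphs of large dichromatic number. They choose a coloring in which a given set of colors covers as many vertices as possible, and they obtain the subdivision from the fact that recolorings and Kempe switches cannot improve an extremal choice. We likewise color as many vertices as possible with a given set of colors, and we switch between a color class and the uncolored vertices. If no switch gains a vertex, then some large uncolored set has small independence number. Such a set contains a part so dense that few edges of $F$ need to be subdivided. To find the switch we group vertices by their neighborhoods in an independent set, a device of Erd\H{o}s and Szemer\'edi~\cite{ES} that is also used in~\cite{FLS}.

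The switching argument needs a host graph with not many more than $m$ vertices, so the second half of the proof reduces the problem to such graphs. Reductions of this type were developed for minors by Norin, Postle and Song~\cite{NPS} and by Delcourt and Postle~\cite{DP}. The role of small dense subgraphs for subdivisions is studied in~\cite{IKKL}. A particular difficulty here is that $h$ may be arbitrarily large in terms of $m/h$, so that no step may lose a factor of $\log h$. We do not use Theorem~\ref{thm:clique}, and we claim no novelty in the case of complete graphs.

Section~\ref{sec:prelim} collects our tools. Section~\ref{sec:small} contains the switching argument, and Section~\ref{sec:large} contains the reduction and the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:open} we prove Proposition~\ref{prop:lower} and state two questions.

\paragraph*{Notation.}
Graphs are finite and simple, and $\log$ has base $2$. We write $N(x)$ for the neighborhood of $x$, $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$, and $\alpha(A)$ for the largest size of an independent subset of $A$.

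Throughout, $F$ has $h$ vertices and $m\ge2h$ edges, and
\[D:=m/h,\qquad \lambda:=\log D,\qquad d:=\lceil m/\lambda\rceil .\]
Note that $D\le h/2$. A graph is \emph{$F$-free} if it contains no subdivision of $F$. A quantity is \emph{moderate} if it is at most $\lambda^c$, where $c$ is a constant independent of $F$ and of the host graph. From Lemma~\ref{lem:drc} onwards, $D$ is assumed to be sufficiently large in terms of these constants, unless we say otherwise. In particular, moderate quantities are smaller than any fixed positive power of $D$.

\section{Preliminaries}\label{sec:prelim}
We begin with the published results on which the proof relies. A graph is \emph{$k$-linked} if it has at least $2k$ vertices and any $k$ disjoint pairs of vertices can be joined by $k$ disjoint paths.

\begin{theorem}[Mader~\cite{Mader}; Thomas and Wollan~\cite{TW}]\label{thm:linked}
Every graph of average degree at least $4k$ has a $k$-connected subgraph. Every $10k$-connected graph is $k$-linked.
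\end{theorem}

\begin{theorem}[Haxell~\cite{Haxell}]\label{thm:haxell}
Let $\mathcal H_1,\dots,\mathcal H_r$ be families of sets of size at most $\ell$. Suppose that for every non-empty $I\subseteq\{1,\dots,r\}$ and every set $W$ with $|W|\le2\ell|I|$, some member of $\bigcup_{i\in I}\mathcal H_i$ avoids $W$. Then one can choose pairwise disjoint sets, one from each family.
\end{theorem}

\begin{theorem}[Beck and Fiala~\cite{BF}]\label{thm:bf}
Let $\mathcal S$ be a family of subsets of a finite set, with no element in more than $t$ of them, and let $p\in[0,1]$. Then there is a set $Y$ with $\bigl||Y\cap S|-p|S|\bigr|\le t$ for all $S\in\mathcal S$.
\end{theorem}

\begin{theorem}[Chekuri and Chuzhoy~\cite{CC}; Alon, Ding, Oporowski and Vertigan~\cite{ADOV}]\label{thm:tw}
Graphs without a $g\times g$ grid minor have treewidth at most $g^{O(1)}$. For $w,\Delta\ge1$, the vertices of a graph of treewidth at most $w$ and maximum degree at most $\Delta$ can be colored red and blue so that every monochromatic component has at most $24w\Delta$ vertices.
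\end{theorem}

Our first lemma extends the standard derivation of Theorem~\ref{thm:density} to minors with small branch sets.

\begin{lemma}\label{lem:minor}
Let $G$ be $F$-free, and let $J$ be a minor of $G$ whose branch sets have at most $D$ vertices each. Then $J$ has average degree less than $100m$. In particular, this holds for every subgraph of $G$.
\end{lemma}
\begin{proof}
Otherwise $J$ has a $25m$-connected subgraph $J'$, whose vertices we identify with their branch sets. For each $v\in V(F)$ in turn, reserve a branch set $B_v$ of $J'$ that is not yet reserved. At most $h+2m\le3m$ sets will ever be reserved, so $B_v$ has at least $22m$ unreserved neighbors in $J'$. Some vertex $b_v\in B_v$ has neighbors in at least $22m/D\ge h$ of them. Reserve one of these sets, say $B_{v,e}$, for each edge $e$ of $F$ at $v$.

Deleting the sets $B_v$ from $J'$ leaves an $m$-linked graph. Join $B_{u,e}$ to $B_{v,e}$ in this graph, for all edges $e=uv$ of $F$, by disjoint paths. These lift to a subdivision of $F$ in $G$ with branch vertices $b_v$, a contradiction.
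\end{proof}

A pair of distinct vertices is \emph{$\kappa$-poor} if it has fewer than $\kappa$ common neighbors. A set $A$ is \emph{$\kappa$-rich} if each of its vertices lies in at most $h/D$ $\kappa$-poor pairs within $A$. Subsets of rich sets are rich. Given an injection $\varphi$ from $V(F)$ to a host graph, to \emph{route} a set of edges of $F$ is to join $\varphi(u)$ to $\varphi(v)$, for each edge $uv$ in the set, by internally disjoint paths with no inner vertex in $\varphi(V(F))$.

\begin{lemma}\label{lem:route}
Let $A$ be $\kappa$-rich, where $|A|,\kappa\ge10h$, and let $\varphi:V(F)\to A$ be a uniformly random injection. With probability at least $8/9$, every set $E'$ of at most $\kappa/2$ edges of $F$ can be routed using at most $|E'|+2h$ inner vertices.
\end{lemma}
\begin{proof}
The expected number of edges mapped to poor pairs is at most $m(h/D)/(|A|-1)\le h/9$. So with probability at least $8/9$ there are at most $h$ of them. Assume this. For each edge of $E'$ mapped to a poor pair $xy$, choose a different vertex $z\in A\setminus\varphi(V(F))$ such that neither $xz$ nor $zy$ is poor, and replace $xy$ by these two pairs. At most $2h+2h/D<|A|$ vertices are excluded at each choice. We now have at most $|E'|+h$ pairs, none of them poor. Since $|E'|+3h\le\kappa$, we can greedily give them distinct common neighbors that are not yet in use.
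\end{proof}

Rich sets are found by dependent random choice, as in~\cite{AKS,FLS}.

\begin{lemma}\label{lem:drc}
Let $M\ge2$ be moderate and let $b>0$. Let $A,B$ be vertex sets, not necessarily disjoint, with $1\le|A|\le m$ and $|B|\le bM$. If every vertex of $A$ has at least $b/M$ neighbors in $B$, then $A$ has a $bM^{-121}$-rich subset of size at least $|A|D^{-1/10}/2$.
\end{lemma}
\begin{proof}
Put $r:=\lfloor\lambda/(20\log M)\rfloor\ge\lambda/(40\log M)$. Choose $r$ vertices of $B$ uniformly and independently, and let $A'$ be their common neighborhood in $A$. Each vertex of $A$ lies in $A'$ with probability at least $M^{-2r}\ge D^{-1/10}$. As $|B|\ge b/M$, each $bM^{-121}$-poor pair lies in $A'$ with probability at most $M^{-120r}\le D^{-3}$. So the expected number of vertices lying in more than $h/D$ poor pairs within $A'$ is at most $|A|^2D^{-3}\cdot D/h\le|A|/D$. Deleting them leaves a rich set of expected size at least $|A|(D^{-1/10}-D^{-1})$.
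\end{proof}

The last lemma of this section splits an $F$-free graph of bounded degree into small pieces. Its first claim follows the eigenvalue count of Arora, Barak and Steurer~\cite{ABS}, with a truncation as in~\cite{GMT}.

\begin{lemma}\label{lem:partition}
Let $10^5\le R\le D^{1/100}$. Every $F$-free graph with $n$ vertices and maximum degree at most $mR$ has a vertex partition into parts of size at most $mR^{120}$ such that at most $nm/R$ edges join different parts.
\end{lemma}
\begin{proof}
Put $N:=mR^{120}$. By induction, it suffices to find in every such graph $H$ a non-empty set $X$ with $|X|\le N$ and $e(X,V(H)\setminus X)\le|X|m/R$. Suppose that there is none. Then all degrees lie between $m/R$ and $mR$.

For $g:V(H)\to[0,\infty)$ put $\mathcal E(g):=\sum_{xy\in E(H)}(g(x)-g(y))^2$ and $\mathcal V(g):=\sum_x\deg(x)g(x)^2$. If the support of $g$ has at most $N$ vertices, then integration over the level sets of $g^2$ and the Cauchy--Schwarz inequality give
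\begin{equation}\label{eq:cheeger}
R^{-2}\mathcal V(g)\le\sum_{xy\in E(H)}|g(x)^2-g(y)^2|\le\sqrt{2\mathcal E(g)\mathcal V(g)},\qquad\text{so}\qquad \mathcal E(g)\ge\frac{\mathcal V(g)}{2R^4}.
\end{equation}
Let $S$ be the symmetric matrix with entry $(\deg(x)\deg(y))^{-1/2}$ for adjacent $x,y$, and $0$ elsewhere. Its eigenvalues lie in $[-1,1]$, and it fixes the vector $v:=(\sqrt{\deg(x)})_x$. Every standard basis vector $e_x$ satisfies $\|Se_x\|^2\le R/m$, so $\tr S^2\le nR/m$.

\paragraph{Claim 1.} At most $8R^2n/N$ eigenvalues of $S$ exceed $1-R^{-5}$.
\begin{proof}
Put $\tilde S:=(I+S)/2$. Fix $x$ and consider $f=\tilde S^iSe_x$ for some $i\ge0$. This vector is non-negative, and $\langle f,v\rangle=\sqrt{\deg(x)}$. Suppose that $\|f\|^2\ge4R^2/N$. Define
\[g(y):=\frac{f(y)}{v(y)},\qquad \theta:=\frac{\|f\|^2}{4\langle f,v\rangle},\qquad g':=\max\{g-\theta,0\}.\]
Then $\mathcal V(g')\ge\|f\|^2-2\theta\langle f,v\rangle=\|f\|^2/2$. The degrees in the support of $g'$ sum to at most $\langle f,v\rangle/\theta\le Nm/R$, so this support has at most $N$ vertices. By~\eqref{eq:cheeger},
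\[\langle f,(I-S)f\rangle=\mathcal E(g)\ge\mathcal E(g')\ge\|f\|^2/(4R^4).\]
The eigenvalues of $\tilde S$ lie in $[0,1]$, so $\|\tilde Sf\|^2\le\langle f,\tilde Sf\rangle\le(1-R^{-4}/8)\|f\|^2$.

Let $s:=\lfloor R^5/4\rfloor-1$. Since $(1-R^{-4}/8)^s\le R^{-120}$ and $\tilde S$ never increases norms, we obtain $\|\tilde S^sSe_x\|^2\le4R^2/N$. Summing over $x$ gives $\tr(S^2\tilde S^{2s})\le4R^2n/N$. Each eigenvalue in the claim contributes at least $(1-R^{-5})^{2s+2}\ge1/2$ to this trace, and no contribution is negative.
\end{proof}

We now contract random connected sets. Put $T:=R^{30}$. Independently, let each vertex be a \emph{root} with probability $1/T$, and otherwise let it point to a uniformly random neighbor. The components of the graph formed by the pointers are called \emph{clusters}.

Two vertices $x,x'$ lie in one cluster exactly if there is a path between them with a vertex $z$ such that all other vertices of the path point along it towards $z$. The probability that the vertices of a given path $x_0\dots x_i$ point along it towards $x_i$ is
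\[\prod_{j<i}\frac{1-1/T}{\deg(x_j)}\le R\prod_{j<i}(1-1/T)S(x_j,x_{j+1}).\]
Put $Z:=\sum_{i\ge0}(1-1/T)^iS^i$. Summed over all paths between $x$ and $x'$ and all choices of $z$, the probabilities total at most $R^2Z^2(x,x')$.

\paragraph{Claim 2.} Let $\Sigma$ be the sum of $e(C,C')^2$ over all pairs of distinct clusters. Then $\E\Sigma\le2R^{27}mn$.
\begin{proof}
We count quadruples $(x,y,x',y')$ such that $xy$ and $x'y'$ are edges, $x,x'$ lie in one cluster, and $y,y'$ lie in another. The two witnessing paths are disjoint, and events on disjoint paths are independent. The adjacency matrix is entrywise at most $mRS$. Hence $\E\Sigma\le R^4(mR)^2\tr(S^2Z^4)$.

An eigenvalue $\nu$ of $S$ corresponds to the eigenvalue $(1-(1-1/T)\nu)^{-1}$ of $Z$. This is at most $T$, and it is at most $R^5$ if $\nu\le1-R^{-5}$. By Claim 1,
\[\tr(S^2Z^4)\le R^{20}\cdot nR/m+T^4\cdot8R^2n/N\le2R^{21}n/m.\qedhere\]
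\end{proof}

Every cluster contains a root or a directed cycle of pointers. A given vertex lies on such a cycle with probability at most $\sum_{i\ge2}(1-1/T)^iR/m\le1/T$. So the expected number of clusters is at most $2n/T$. Moreover $Z^2v=T^2v$, so the cluster of a given vertex has expected size at most $R^3T^2=R^{63}$. It therefore has more than $D$ vertices with probability at most $R^{-37}$.

By Markov's inequality there is an outcome in which $\Sigma\le8R^{27}mn$, there are at most $8n/T$ clusters, and at most a quarter of the edges meet clusters with more than $D$ vertices. Call the other clusters \emph{small}. The graph $H$ has at least $mn/(2R)$ edges, and at most $Dn/2\le mn/(8R)$ lie inside small clusters. Hence at least $mn/(4R)$ edges join distinct small clusters. By the Cauchy--Schwarz inequality, at least $(mn/(4R))^2/\Sigma\ge mn/(128R^{29})$ pairs of small clusters are adjacent. The small clusters thus form a minor of average degree at least $mR/512\ge100m$, contrary to Lemma~\ref{lem:minor}.
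\end{proof}

\section{Graphs of small order}\label{sec:small}
This section treats host graphs whose order is a moderate multiple of $m$. For later use we allow a few forbidden colors at each vertex. All colorings in this section are proper and avoid the forbidden colors.

\begin{theorem}\label{thm:small}
For every $c\ge1$ there is an integer $c'$ such that the following holds for large $D$. If $G$ is $F$-free and has at most $m\lambda^c$ vertices, and at most $3d$ colors are forbidden at each vertex, then $G$ can be colored from any palette of $c'd$ colors.
\end{theorem}

We fix
\[L:=\lambda^{1/1000},\qquad R:=L^{1/240},\qquad K:=10^5d.\]
The heart of the proof is that $K$ colors suffice for almost all vertices.

\begin{lemma}\label{lem:switch}
Let $G$ be as in Theorem~\ref{thm:small}, with $n$ vertices. Then all but at most $102n/R+d$ vertices of $G$ can be colored from any palette of $K$ colors.
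\end{lemma}

A profitable switch needs a large independent set with few neighbors in some color class. The next lemma provides the independent set, and the one after it controls the neighbors.

\begin{lemma}\label{lem:indep}
Let $G$ be $F$-free and let $M\ge2$ be moderate. Suppose that $|A|\ge mD^{-1/2}$, that $|B|\le mM$, and that every vertex of $A$ has at least $m/M$ neighbors in $B$. Then $\alpha(A)\ge\lambda/(500\log M)$.
\end{lemma}
\begin{proof}
We may assume that $|A|\le m$. Put $q:=M^{-121}/4$. By Lemma~\ref{lem:drc}, there is a $4qm$-rich set $A_1\subseteq A$ with $|A_1|\ge10hD^{1/4}$.

Let $A_2\subseteq A_1$ have at least $10h$ vertices. More than a $q$-fraction of its pairs are non-adjacent. Indeed, otherwise a random injection $V(F)\to A_2$ maps at most $2qm$ edges to non-adjacent pairs with probability at least $1/2$. By Lemma~\ref{lem:route}, these edges can be routed for some injection, which gives a subdivision of $F$. So some vertex of $A_2$ has at least $q|A_2|/2\ge M^{-124}|A_2|$ other vertices of $A_2$ as non-neighbors.

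Starting from $A_1$, repeatedly choose such a vertex and pass to these non-neighbors. The chosen vertices are independent, and at least $\log(D^{1/4})/(124\log M)$ of them are chosen before fewer than $10h$ vertices remain.
\end{proof}

\begin{lemma}\label{lem:common}
Let $G$ be $F$-free, and let $A_0,X$ be vertex sets with $|A_0|\ge mD^{-1/10}$ and $|X|\le mL$. Then there are $A\subseteq A_0$ and $B\subseteq X$ with $|A|\ge mD^{-3/10}$ and $|B|\le4m$ such that every vertex of $A$ has at most $2m/L$ neighbors in $X\setminus B$.
\end{lemma}
\begin{proof}
If half of the vertices of $A_0$ have at most $m/L$ neighbors in $X$, take these vertices and $B=\emptyset$. Otherwise Lemma~\ref{lem:drc} gives an $mL^{-121}$-rich set $A_1\subseteq A_0$ with $|A_1|\ge mD^{-1/5}/4$.

Put $\tau:=L^{-122}$. For non-empty $A\subseteq A_1$ and $u\in X$, let $p_u(A):=|N(u)\cap A|/|A|$. Call $A$ \emph{uniform} if for every $f\in[0,1]^X$, all but at most $\tau|A|$ vertices $y\in A$ satisfy
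\begin{equation}\label{eq:uniform}
\sum_{u\in N(y)\cap X}f_u\ge\langle f,p(A)\rangle-\tau mL .
\end{equation}
We find such a set by an energy increment, as in the weak regularity lemma~\cite{FK}.

\paragraph{Claim 1.} There is a uniform set $A_2\subseteq A_1$ with $|A_2|\ge2mD^{-3/10}$.
\begin{proof}
Suppose that $f$ shows that $A$ is not uniform. Let $A^-$ consist of $\lceil\tau|A|\rceil$ vertices violating~\eqref{eq:uniform}, and put $A^+:=A\setminus A^-$ and $a:=|A^-|/|A|$. Then $\langle f,p(A)-p(A^-)\rangle>\tau mL$, so $\|p(A)-p(A^-)\|^2\ge\tau^2mL$. Since $p(A)=ap(A^-)+(1-a)p(A^+)$, we get
\[a\|p(A^-)\|^2+(1-a)\|p(A^+)\|^2\ge\|p(A)\|^2+\tau^3mL .\]
Passing to $A^-$ or $A^+$ therefore raises $\|p(A)\|^2$ by at least $\tau^3mL$ and keeps at least a $\tau$-fraction of the vertices. As $\|p(A)\|^2\le mL$, this can happen at most $\tau^{-3}$ times. Starting from $A_1$, we end with a uniform set of size at least $2^{-\tau^{-4}}|A_1|\ge2^{-\sqrt\lambda}|A_1|$.
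\end{proof}

Write $p_u:=p_u(A_2)$ and $B:=\{u\in X:p_u\ge L^{-2}\}$. On average, a vertex of $A_2$ has at most $m/L$ neighbors in $X\setminus B$. So at least half of them have at most $2m/L$, and these form $A$. It remains to bound $|B|$.

\paragraph{Claim 2.} $|B|\le4m$.
\begin{proof}
Suppose not. For $x,y\in A_2$ put $w(x,y):=\sum_{u\in B\cap N(x)\cap N(y)}p_u^{-2}$, and call $(x,y)$ \emph{light} if $w(x,y)<|B|-m$. Apply~\eqref{eq:uniform} with $f_u=L^{-2}p_u^{-1}$ on $B$ and $f_u=0$ elsewhere. It shows that all but $\tau|A_2|$ vertices $x$ satisfy
\[\sum_{u\in B\cap N(x)}p_u^{-1}\ge|B|-\tau mL^3.\]
For such an $x$, apply~\eqref{eq:uniform} with $f_u=L^{-4}p_u^{-2}$ on $B\cap N(x)$ and $f_u=0$ elsewhere. It shows that $w(x,y)\ge|B|-\tau m(L^3+L^5)$ for all but $\tau|A_2|$ vertices $y$. Hence at most $2\tau|A_2|^2$ ordered pairs are light.

Let $\varphi:V(F)\to A_2$ be a random injection. In expectation, at most $4\tau m$ edges are mapped to light pairs. For $u\in B$, let $m_u$ count the edges of $F$ with both ends mapped into $N(u)$. We have
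\[\E m_u=m\left(p_u^2-\frac{p_u(1-p_u)}{|A_2|-1}\right)\ge p_u^2m-h,\qquad \E m_u^2\le p_u^4m^2+2hm,\]
the latter because each edge meets at most $2h$ edges. So $\E(m_u-p_u^2m)^2\le4hm$. Call $u$ \emph{overloaded} if $m_u>2p_u^2m$. This has probability at most $4L^8h/m$, so the expected number of overloaded vertices is at most $4L^9h$.

We can therefore fix $\varphi$ such that at most $12\tau m$ edges are mapped to light pairs, at most $12L^9h$ vertices are overloaded, and the conclusion of Lemma~\ref{lem:route} holds with $\kappa=mL^{-121}$. Route the edges that are mapped to light pairs. Let $B_0$ consist of the inner vertices used for this, the overloaded vertices and $\varphi(V(F))$. Then $|B_0|\le13\tau m$, so $B_0$ contributes at most $13\tau mL^4\le m$ to each $w(x,y)$.

Let $E'$ be any set of the remaining edges. Let $W$ consist of the vertices of $B\setminus B_0$ that are adjacent to the images of both ends of some edge in $E'$. Summing the weights over $E'$ gives
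\[(|B|-2m)|E'|\le\sum_{u\in W}m_up_u^{-2}\le2m|W|,\]
so $|W|\ge|E'|$. By Hall's theorem, the remaining edges can be routed through distinct vertices of $B\setminus B_0$. This completes a subdivision of $F$, a contradiction.
\end{proof}
The sets $A$ and $B$ are thus as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Delete the vertices of degree greater than $mR$. By Lemma~\ref{lem:minor}, there are at most $100n/R$ of them. Apply Lemma~\ref{lem:partition} with parameter $R^2$ to the rest, obtaining parts of size at most $mL$. Then delete the at most $2n/R$ vertices that have more than $m/R$ neighbors outside their part. From now on we work in the remaining graph $G'$. By merging parts of size at most $m$, we may assume that there are at most $\lambda^c+1$ parts.

Choose a partial coloring of $G'$ from the palette that colors as many vertices as possible, and let $I_1,\dots,I_K$ be its color classes. Suppose that more than $d$ vertices are uncolored. Then some part $X$ contains a set $A_0$ of at least $mD^{-1/10}$ uncolored vertices. Take $A$ and $B$ from Lemma~\ref{lem:common}. Every vertex of $A$ has at most $2m/L+m/R\le2m/R$ neighbors outside $B$.

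\paragraph{Claim 1.} There are a color $j$, a set $J\subseteq I_j$ and a set $A'\subseteq A$ with $|A'|\ge mD^{-1/2}$ such that for every $y\in A'$,
\begin{itemize}
\item $j$ is not forbidden at $y$,
\item $N(y)\cap I_j=J$ and $|J|\le4\deg(y)/K$.
\end{itemize}
\begin{proof}
Put $q:=\lambda^{-c-1}$. Let $\pi_j$ be the distribution of a random subset of $I_j$ that contains each vertex of $I_j\cap B$ with probability $1/2$ and each other vertex of $I_j$ with probability $q$, independently. Since $-\log(1-q)\le2q$, every $y\in A$ satisfies
\[\sum_{j=1}^K-\log\pi_j(N(y)\cap I_j)\le|B|+\frac{2m}{R}\log\frac1q+2qn\le5m .\]
So at most $K/4$ colors $j$ have $\pi_j(N(y)\cap I_j)<2^{-20m/K}$. At most $K/4$ colors have $|N(y)\cap I_j|>4\deg(y)/K$, and at most $K/4$ are forbidden at $y$. Call the other colors \emph{good} for $y$.

Some color $j$ is good for at least $|A|/4$ vertices. Their neighborhoods in $I_j$ take at most $2^{20m/K}\le D^{1/10}$ values, because $\pi_j$ has total mass $1$. Let $J$ be the most frequent value, and let $A'$ be the set of those vertices that attain it.
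\end{proof}

\paragraph{Claim 2.} $\alpha(A')\le|J|$.
\begin{proof}
Let $S\subseteq A'$ be a non-empty independent set. Then $S\cup J$ is a union of components of the bipartite graph $G'[S\cup I_j]$. Perform the Kempe switch on it: uncolor $J$ and give color $j$ to $S$. The result is again a partial coloring, so maximality gives $|S|\le|J|$.
\end{proof}

Put $s:=\alpha(A')\ge1$. By the two claims, every vertex of $A'$ has degree at least $Ks/4$.

\textbf{Case 1:} $Ks\ge16m/R$. Then every vertex of $A'$ has at least $Ks/8$ neighbors in $B$, and in particular $Ks\le32m$. So $M:=128m/(Ks)$ lies between $4$ and $8R$. Lemma~\ref{lem:indep} applies to $A'$ and $B$, and gives the contradiction
\[s\ge\frac{\lambda}{500M}=\frac{\lambda K}{64000\,m}\,s>s.\]

\textbf{Case 2:} $Ks<16m/R$. Then $s<\lambda/R$. All degrees in $A'$ are at least $K/4\ge m/\lambda$, so Lemma~\ref{lem:indep} applies to $A'$ and $V(G')$ with $M=\lambda^c$. It gives $s\ge\lambda/(500c\log\lambda)$. This is a contradiction, because $R$ is a fixed positive power of $\lambda$.

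Hence at most $d$ vertices of $G'$ are uncolored.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Apply Lemma~\ref{lem:switch} repeatedly to the uncolored vertices, with $K$ new colors each time. One round reduces their number from $n$ to at most $n/\sqrt R+d$. After $\lceil480000(c+1)\rceil$ rounds, at most $m/\lambda+2d\le3d$ vertices remain. These can be colored greedily with $6d$ further colors.
\end{proof}

\section{Graphs of arbitrary order}\label{sec:large}
We now remove the restriction on the order. The following decomposition makes this possible.

\begin{theorem}\label{thm:structure}
There is an absolute constant $c\ge1$ such that the following holds for large $D$. The vertex set of every $F$-free graph can be divided into eight classes, and each class into a sequence of sets of size at most $m\lambda^c$, so that every vertex has at most $3d$ neighbors in the earlier sets of its class.
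\end{theorem}

The first two lemmas reduce Theorem~\ref{thm:structure} to graphs of bounded degree. For a vertex set $W$, let $\Gamma(W)$ consist of $W$ and all vertices with at least $d$ neighbors in $W$. The contraction of stars in the next proof is in the spirit of~\cite{NPS}.

\begin{lemma}\label{lem:gamma}
There is a moderate $\Lambda\ge1$ such that $|\Gamma(W)|\le\Lambda|W|$ for every vertex set $W$ in an $F$-free graph.
\end{lemma}
\begin{proof}
We first treat sets of size at most $m$, with a lower threshold than $d$.

\paragraph{Claim 1.} If $|S|\le m$, then at most $P:=2m(2\lambda^3)^{121}$ vertices have at least $m\lambda^{-3}$ neighbors in $S$.
\begin{proof}
Let $B$ be the set of these vertices, and suppose that $|B|>P$. By double counting, at least $m/(2\lambda^3)$ vertices of $S$ have at least $|B|/(2\lambda^3)$ neighbors in $B$. Lemma~\ref{lem:drc}, with $b=|B|$ and $M=2\lambda^3$, gives a $2m$-rich set of size at least $10h$. By Lemma~\ref{lem:route}, all edges of $F$ can then be routed, a contradiction.
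\end{proof}

Put $\ell:=\lceil600\lambda\rceil$ and $\Lambda:=1+8\ell P/d$. Suppose that $T:=\Gamma(W)\setminus W$ has more than $8\ell P|W|/d$ vertices. Keep exactly $d$ edges from each vertex of $T$ to $W$. The resulting bipartite graph has more than $d|T|/2+4\ell P|W|$ edges. So it has a non-empty subgraph, with sides $T'\subseteq T$ and $W'\subseteq W$, in which all degrees in $T'$ are at least $d/2$ and all degrees in $W'$ are at least $4\ell P$. We work in this subgraph.

Call $y,y'\in T'$ \emph{partners} if they have at least $d/(4\ell)$ common neighbors. By Claim 1, each vertex has at most $P$ partners, itself included. Take a maximal family of disjoint stars, each with its center in $W'$ and with $\ell$ leaves of which no two are partners. A vertex of $W'$ that is not a center has fewer than $\ell P$ neighbors that are not leaves, since otherwise we could add a star greedily. So it is adjacent to at least $3\ell P\ge3\ell d$ leaves. At most $\ell d|W'|$ edges meet leaves, and hence at least two thirds of the vertices of $W'$ are centers.

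The leaves of a star are adjacent to at least $\ell d/2-\binom\ell2d/(4\ell)-1\ge\ell d/4$ vertices of $W'$ other than its center. Contracting the stars therefore gives a minor on $W'$ of average degree at least $\ell d/6\ge100m$. As $\ell+1\le D$, this contradicts Lemma~\ref{lem:minor}.
\end{proof}

\begin{lemma}\label{lem:layers}
Let $G$ be $F$-free, let $\delta>0$, and let $G_0$ be a spanning subgraph of $G$ all of whose subgraphs have average degree at most $\delta$. Then $V(G)$ has a partition into layers $U_0,U_1,\dots$ such that every vertex of $U_i$ has
\begin{itemize}
\item at most $4\Lambda\delta$ neighbors in $U_i$ in the graph $G_0$,
\item fewer than $d$ neighbors in $\bigcup_{j\ge i+2}U_j$ in the graph $G$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Psi(W)$ be the set of vertices of degree greater than $4\Lambda\delta$ in $G_0[W]$. Then $|\Psi(W)|\le|W|/(4\Lambda)$. Start with $V_0=V(G)$ and $V_i=\emptyset$ for $i\ge1$. Repeatedly replace $V_i$ by $\Psi(V_{i-1})\cup\Gamma(V_{i+1})$, simultaneously for all $i\ge1$. Both operators are monotone, so the sets only grow. The bounds $|V_i|\le(2\Lambda)^{-i}|V(G)|$ are preserved, since
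\[\frac{(2\Lambda)^{-(i-1)}}{4\Lambda}+\Lambda(2\Lambda)^{-(i+1)}=(2\Lambda)^{-i}.\]
The process therefore stabilizes, with $V_0\supseteq V_1\supseteq\cdots$ and with $V_i=\emptyset$ for large $i$. Put $U_i:=V_i\setminus V_{i+1}$. A vertex of $U_i$ lies neither in $\Psi(V_i)$ nor in $\Gamma(V_{i+2})$, which gives both properties.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $H$ be $F$-free, with maximum degree at most $\Delta:=400\Lambda m$. Then $V(H)$ can be partitioned into red and blue groups, each of size at most a moderate multiple of $m$, with the following property. If $H_0$ is the spanning subgraph formed by the edges between distinct groups of the same color, then all subgraphs of $H_0$ have average degree at most $d/(4\Lambda)$.
\end{lemma}
\begin{proof}
Define, in this order,
\[\kappa:=\left\lfloor\frac d{40\Lambda}\right\rfloor,\qquad N:=m\left(\frac m\kappa\right)^{120},\qquad M:=\frac\Delta\kappa,\qquad \sigma:=\frac\kappa M,\]
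\[z:=\frac{\sigma\kappa}{8MN},\qquad N':=m\left(\frac mz\right)^{120},\qquad \mu:=\frac{\sigma\kappa^2}{8MNN'}.\]
The number $M$ is moderate, and each of the others is within a moderate factor of $m$. Lemma~\ref{lem:partition} applies to every subgraph of $H$, both with parameter $m/\kappa$ and with parameter $m/z$.

Take a maximal family of edge-disjoint $\kappa$-connected subgraphs of $H$ with at most $N$ vertices each, and call them \emph{cells}. Every vertex lies in at most $M$ cells. Every graph formed by edges outside the cells has average degree less than $8\kappa$. Indeed, otherwise Lemma~\ref{lem:partition} would give a subgraph of it with at most $N$ vertices and average degree at least $6\kappa$, and Theorem~\ref{thm:linked} would give a further cell.

Let $Q$ be the graph on the cells in which two cells are adjacent if they share at least $\mu$ vertices. Its maximum degree is at most $MN/\mu$, which is moderate.

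\paragraph{Claim 1.} The cells have an ordering in which each cell $C$ has at most $\sigma$ vertices that lie in earlier cells not adjacent to $C$ in $Q$.
\begin{proof}
It suffices to find a suitable last cell in every non-empty subfamily $\mathcal C$. Apply Lemma~\ref{lem:partition} with parameter $m/z$ to the union of $\mathcal C$, which has at most $N|\mathcal C|$ vertices. Call a vertex \emph{bad} if it has at least $\kappa/2$ neighbors outside its part in this union. There are at most $4zN|\mathcal C|/\kappa$ bad vertices. So some $C\in\mathcal C$ contains at most $4MzN/\kappa=\sigma/2$ of them.

Say that a cell \emph{occupies} a part if it has at least $\kappa/2$ vertices there. If $x$ is not bad, then every cell of $\mathcal C$ containing $x$ occupies the part of $x$. The cell $C$ occupies at most $2N/\kappa$ parts, and each part is occupied by at most $2MN'/\kappa$ cells. So at most $4MNN'/\kappa^2$ cells of $\mathcal C$ contain a vertex of $C$ that is not bad. Those among them that are distinct from $C$ and not adjacent to it cover at most $4MNN'\mu/\kappa^2=\sigma/2$ vertices of $C$.
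\end{proof}

\paragraph{Claim 2.} The treewidth of $Q$ is moderate.
\begin{proof}
Put $p:=\kappa/(8N)$ and $\ell:=\lceil4N/\kappa\rceil$. Choose a moderate integer $g$ so large that $w:=6Mm/g$ satisfies
\[3w\le p\mu/2\qquad\text{and}\qquad4\ell w<\kappa.\]
Note that $h\le m/g\le w$. By Theorem~\ref{thm:tw}, it suffices to show that $Q$ has no $g\times g$ grid minor.

Suppose that it has one. Let $T_i$ be the union of the branch sets in row $i$ and column $i$. The sets $T_1,\dots,T_g$ are connected and pairwise intersecting, and no cell lies in more than two of them. Fix cells $C_i\in T_i$. Greedily divide $V(F)$ into classes $X_1,\dots,X_g$, each with degree sum at most $2m/g+h\le3m/g$. For every edge $uv$ of $F$ with $u\in X_i$ and $v\in X_j$, choose a path of $Q$ from $C_i$ to $C_j$ inside $T_i\cup T_j$, possibly a single cell. Each cell lies on at most $6m/g$ of these paths.

Form a subdivision $F'$ of $F$ by replacing each edge with a path that has one edge for each cell on its chosen path, in order. Let $C(e)$ be the cell belonging to an edge $e$ of $F'$. For $u\in X_i$ put $S(u):=V(C_i)$. For a subdivision vertex $u$ with incident edges $e,e'$ put $S(u):=V(C(e))\cap V(C(e'))$. All these sets have at least $\mu$ vertices. A vertex of $H$ lies in $C(e)$ for at most $w$ edges $e$, and hence in $S(u)$ for at most $2w+h\le3w$ vertices $u$.

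Apply Theorem~\ref{thm:bf} to the vertex sets of the cells and their pairwise intersections. Each vertex lies in at most $M^2$ of these sets, and $M^2\le p\mu/2\le\kappa/8$. We obtain a set $Y$ that has at most $\kappa/4$ vertices in each cell and at least $p\mu/2\ge3w$ vertices in each $S(u)$. By Hall's theorem, there is an injection $\varphi$ on $V(F')$ with $\varphi(u)\in S(u)\cap Y$ for all $u$.

For every edge $e=uv$ of $F'$, take $\kappa$ internally disjoint paths from $\varphi(u)$ to $\varphi(v)$ in $C(e)$. At most $\kappa/4$ of them have an inner vertex in $Y$, and at most $\kappa/4$ have more than $\ell$ inner vertices. Let $\mathcal H_e$ consist of the interiors of the others, so that $|\mathcal H_e|\ge\kappa/2$. Let $I$ be a non-empty set of edges of $F'$. A set of at most $2\ell|I|$ vertices meets, in total, at most $2\ell w|I|<\kappa|I|/2$ members of the families $\mathcal H_e$ with $e\in I$. Theorem~\ref{thm:haxell} thus provides disjoint interiors for all edges. This yields a subdivision of $F'$, and hence of $F$, a contradiction.
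\end{proof}

Let $Q^2$ be the graph that joins cells at distance at most two in $Q$. Replacing each bag of a tree decomposition of $Q$ by its closed neighborhood gives a tree decomposition of $Q^2$. So $Q^2$ has moderate treewidth and moderate maximum degree. By Theorem~\ref{thm:tw}, we can color the cells red and blue so that all monochromatic components of $Q^2$ have moderate size.

Assign every vertex of $H$ that lies in a cell to the first such cell in the ordering of Claim 1. The vertices assigned to the cells of one monochromatic component form a group of that color. Every vertex outside the cells forms a red group by itself. The groups have the required size.

Call a vertex of a cell $C$ \emph{exceptional for $C$} if it is assigned to a cell that is neither $C$ nor adjacent to $C$. By Claim 1, there are at most $\sigma$ such vertices. Any two other vertices of $C$ are assigned to cells that are equal or adjacent in $Q^2$, so they are not adjacent in $H_0$. Orient each edge of $H_0$ that lies in a cell towards an end that is exceptional for that cell. All out-degrees are at most $M\sigma=\kappa$. Adding the edges outside the cells, we see that every subgraph of $H_0$ has average degree at most $2\kappa+8\kappa\le d/(4\Lambda)$.
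\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $G$ be $F$-free. Apply Lemma~\ref{lem:layers} with $G_0=G$ and $\delta=100m$. Each layer induces a graph $H$ of maximum degree at most $400\Lambda m$. Take the groups and the graph $H_0$ given by Lemma~\ref{lem:bounded}. Apply Lemma~\ref{lem:layers} again, to $H$ and $H_0$ with $\delta=d/(4\Lambda)$, and call the resulting sets \emph{sublayers}.

The class of a vertex is determined by the parity of its layer, the parity of its sublayer and the color of its group. The sets of a class are the intersections of groups with sublayers that it contains. Order them by decreasing layer, then by decreasing sublayer, and then arbitrarily.

Consider the neighbors of a vertex in the earlier sets of its class. Fewer than $d$ lie in other layers, since those layers are higher by at least two. For the same reason, fewer than $d$ lie in other sublayers of its own layer. The remaining ones are neighbors in $H_0$ within its own sublayer, and there are at most $d$ of those.
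\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be $F$-free. Lemma~\ref{lem:minor} gives $\chi(G)\le100m$, which suffices when $D$ is bounded. For large $D$, apply Theorem~\ref{thm:structure}, and let $c'$ be the constant that Theorem~\ref{thm:small} provides for its exponent $c$. Give each of the eight classes its own palette of $c'd$ colors. Color the sets of each class in order, forbidding at every vertex the colors of its at most $3d$ earlier neighbors. Theorem~\ref{thm:small} shows that every step succeeds. Hence $\chi(G)\le8c'd=O(m/\log D)$.
\end{proof}

\section{Random Graphs and Open Problems}\label{sec:open}
It remains to show that Theorem~\ref{thm:main} is sharp. Part (i) of Proposition~\ref{prop:lower} is the argument of Erd\H{o}s and Fajtlowicz~\cite{EF}. For part (ii) we blow up a random graph whose order depends only on $D$, as Graham, R\"odl and Ruci\'nski~\cite{GRR} did for Ramsey numbers. In both parts we use that every edge of $F$ whose branch vertices are non-adjacent needs a subdivision vertex of its own.

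\begin{proof}[Proof of Proposition~\ref{prop:lower}]
(i) Since $\mader(F)\ge h$, we may assume that $h$ is large and that $m\ge20h\log h$. Consider the random graph $G(n,1/2)$ with $n=\lfloor m/4\rfloor$. By Hoeffding's inequality, a given injection of $V(F)$ maps at most $m/4$ edges to non-adjacent pairs with probability at most $e^{-m/8}$. As $n^he^{-m/8}=o(1)$, the graph is $F$-free with high probability. With high probability it also has independence number at most $3\log n$, and hence chromatic number $\Omega(m/\log h)$.

(ii) We may assume that $D$ is large. Put $r:=\lceil D^{3/2}\rceil$ and $s_0:=1000\log r$. In $G(r,1/2)$, a given set of $s\ge s_0$ vertices contains fewer than $s^2/5$ non-adjacent pairs with probability at most $e^{-s^2/160}$. By the union bound, there is a graph $G_1$ on $r$ vertices, with independence number at most $3\log r$, in which every set $S$ contains at least $(|S|^2-s_0^2)/5$ non-adjacent pairs.

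Put $b:=\lfloor m/(10r)\rfloor$, which is positive because $m\ge2D^2$. Obtain $G$ from $G_1$ by replacing vertices with cliques of size $b$ and edges with complete bipartite graphs. Then $G$ has between $m/20$ and $m/10$ vertices, and $\chi(G)\ge m/(60\log r)=\Omega(m/\log D)$.

Consider $h$ vertices of $G$, of which $x_i$ lie in the $i$th clique. Let $S\subseteq V(G_1)$ contain each vertex $i$ independently with probability $x_i/b$. Then $\E|S|=h/b\ge10\sqrt D$. The number of non-adjacent pairs among our $h$ vertices is $b^2$ times the expected number in $S$. It is therefore at least $(h^2-b^2s_0^2)/5\ge h^2/6$.

Now choose $F$ uniformly among the graphs with $m$ edges on a fixed set of $h$ vertices. Fix an assignment of these vertices to the cliques, with at most $b$ in each. At least a third of all pairs are sent to non-adjacent cliques. By Hoeffding's inequality for sampling without replacement, the probability that at most $m/6$ of these pairs are edges of $F$ is at most $e^{-m/18}$. There are at most $r^h$ assignments, and $r^he^{-hD/18}\to0$ as $D\to\infty$. As $G$ has fewer than $m/6$ vertices, it is $F$-free for almost every $F$.
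\end{proof}

When $m=h^{1+o(1)}$, the bounds that hold for every $F$ no longer match. Our results place $\mader(F)$ between $\Omega(h+m/\log h)$ and $O(m/\log(m/h))$, with random graphs at the upper end. Disjoint unions of small cliques are natural candidates for the lower end.

\begin{problem}
Extend Corollary~\ref{cor:each} by determining $\mader(F)$, up to a constant factor, for each individual graph $F$.
\end{problem}

Finally, one can return to the setting of~\cite{GSS}. Our proof depends on the density bound of Lemma~\ref{lem:minor}, which has no counterpart for directed graphs.

\begin{problem}
Does dichromatic number $O(m/\log(m/h))$ force a subdivision of every digraph with $h$ vertices and $m\ge2h$ arcs?
\end{problem}

\end{document}
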